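\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\calclayout
\newcommand{\eps}{\varepsilon}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\vv}{\mathbf{v}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ac}{ac}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title[A restriction theorem for varieties of tensors]{A polynomial restriction theorem for varieties of tensors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an effective form of Draisma's Noetherianity theorem for parametrized varieties of tensors.
Consider a polynomial transformation that builds a tensor of bounded degree out of~$r$ tensors of degree at most~$d$, over an algebraically closed field.
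We show that membership in its image, and membership in the Zariski closure of its image, are decided by the restriction to a general subspace of dimension~$O(r^{2^d})$.
For images, the exponent must grow exponentially with~$d$.

The theorem has the following consequences:
\begin{itemize}
\item The strength, slice rank and border strength of a form of fixed degree are preserved exactly by a general restriction whose dimension is polynomial in their value.
\item In characteristic zero, every point of an image closure is a limit with pole order at most~$\exp(r^{O(1)})$, whatever the number of variables.
\item Whether a rational form of fixed degree has complex strength (or border strength) at most~$r$ can be decided in randomized time $\exp(r^{O(1)})$ times a polynomial in the input length.
\end{itemize}

The proof brings techniques from the local decoding of polynomials to valued fields.
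It makes no use of Noetherian induction.
\end{abstract}

\maketitle

\section{Introduction}

Most notions of rank measure how efficiently an object can be assembled from simpler ones.
For quadratic forms this is a local matter: a form has rank at most~$r$ precisely when all of its restrictions to subspaces of dimension~$r+1$ do.
As a consequence, one determinant and its images under linear substitutions define the forms of rank at most~$r$ in every number of variables.
Waring rank and tensor rank behave in a similar way, because a decomposition into boundedly many linear forms involves only boundedly many variables.

This explanation is no longer available when the pieces have degree greater than one.
The \emph{strength} of a form~$F$ is the least~$r$ for which
\[
F = g_1h_1+\dots+g_rh_r
\]
with $g_i,h_i$ forms of positive degree, and the \emph{slice rank} is obtained by requiring the~$g_i$ to be linear.
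Strength appears in Schmidt's work on integer points of varieties~\cite{Schmidt} and in Ananyan and Hochster's proof of Stillman's conjecture~\cite{AH}.
A form of strength one may depend on arbitrarily many variables.
Moreover, the forms of strength at most~$r$ need not constitute a closed set~\cite{BBOV}; those in its closure are said to have \emph{border strength} at most~$r$.

Such properties are nevertheless local.
Following work of Derksen, Eggermont and Snowden on cubics~\cite{DES}, Draisma proved that polynomial functors are topologically Noetherian~\cite{Draisma}.
It follows that every closed property of tensors that is stable under linear substitutions is determined by restrictions to some fixed dimension~$N$.
Bik, Draisma, Eggermont and Snowden built a geometric theory on this result.
It includes a version of Chevalley's theorem for images~\cite{BDES,BDS} and, in characteristic zero, a uniform bound on the pole order of the limits needed to reach the closure of an image~\cite{BDESlimits}.

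These theorems come without estimates.
Blatter, Draisma and Ventura gave an algorithm that finds a valid~$N$ for the closure of an image, and pointed out that no explicit value was known even for cubics of slice rank two~\cite{BDV}.
Flavi, Gesmundo, Oneto and Ventura then showed that~$14$ variables suffice in that case, and raised the problem of bounding~$N$ in general~\cite{FGOV}.
Effective bounds on the pole order are asked for in~\cite{BDESlimits}.
A parallel situation occurs over prime fields, where Bhattacharyya et al.\ proved that decomposability into low-degree polynomials is locally characterized, again with no effective bound~\cite{BFHHL}.

More is known for particular ranks if one accepts a loss in the rank.
Tensors of high slice or partition rank have small restrictions of high rank~\cite{Karam,BC,DK,Methawisal}, and strength is polynomially bounded in terms of border strength~\cite{BDLZ}.
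Results of this type do not separate rank~$r$ from rank~$r+1$, and so they do not bound~$N$.

Here we bound~$N$ for the image of an arbitrary polynomial transformation and for its closure, in every characteristic (Theorem~\ref{thm:main}).
The bound is polynomial in the size of the parametrization.

\subsection{Our results}

A \emph{polynomial functor}~$P$ consists of vector spaces~$P_n$, thought of as spaces of tensors in~$n$ variables, together with a restriction $q\cdot A\in P_s$ for each $q\in P_n$ and each $n\times s$ matrix~$A$.
The main example is a direct sum of the functors~$\Sym^e$, where $\Sym^e_n$ is the space of forms of degree~$e$ in~$n$ variables and $(q\cdot A)(x)=q(Ax)$.
A \emph{polynomial transformation} is a family of polynomial maps that commute with restrictions.
A family of sets $Y_n\subseteq P_n$ that is stable under restrictions is \emph{determined in dimension~$N$} if $q\in Y_n$ whenever $q\cdot A\in Y_N$ for all $n\times N$ matrices~$A$.
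Formal definitions are given in Section~\ref{sec:functors}.

\begin{theorem}[Restriction theorem]\label{thm:main}
Let~$k$ be an algebraically closed field and let $1\leq d\leq t$.
Let $\alpha:P\to Q$ be a polynomial transformation over~$k$, where~$P$ has degree at most~$d$ and~$Q$ has degree at most~$t$.
Let~$Z$ be a closed subset of~$P$ that is determined in dimension~$t$, for instance $Z=P$, and put $r=1+\dim P_t$.
Let~$Y$ be either the family of images $\alpha(Z_n)$ or the family of their Zariski closures.

There is an integer $N=O_{d,t}(r^{2^d})$ such that, for every~$n$ and every $F\in Q_n$, the following are equivalent:
\begin{enumerate}
\item $F\in Y_n$;
\item $F\cdot\varphi\in Y_N$ for all $\varphi\in k^{n\times N}$;
\item $F\cdot\varphi\in Y_N$ for a Zariski-dense set of $\varphi\in k^{n\times N}$.
\end{enumerate}
The integer~$N$ depends only on $d$, $t$ and~$r$, and may be replaced by any larger one.
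\end{theorem}

Thus, when~$F$ lies outside~$Y$, a single general restriction shows it.
The bound does not involve the field, the size of~$Q$, or the degrees of the equations of~$Z$.
In characteristic zero, every closed subset of a polynomial functor is the image of the product of a finite-dimensional variety and a polynomial functor~\cite{BDES,BDV}.
The theorem therefore bounds the dimension in Draisma's theorem for any such subset, in terms of the size of a parametrization.

The case of quadratic forms might suggest that~$N$ could be linear in~$r$.
In fact, the best exponent in Theorem~\ref{thm:main} is~$2^{\Theta(d)}$.

\begin{theorem}[Lower bound]\label{thm:lower}
Let $d\geq2$ be even and let $\beta=\frac13(3/2)^{d/2}$.
There are polynomial transformations $\alpha:P\to Q$ between functors of degree at most~$d$, with $r=1+\dim P_d$ arbitrarily large, whose image can be determined in dimension~$N$ only if $N=\Omega_d(r^{\beta})$.
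\end{theorem}

Applied to sums of products, Theorem~\ref{thm:main} gives a bound for every degree and every rank.

\begin{corollary}[Strength under general restrictions]\label{cor:strength}
Let $D\geq2$ and $r\geq1$.
There is an $N=O_D(r^{2^{D-1}})$ with the following property.
A form~$F$ of degree~$D$ in~$n$ variables over an algebraically closed field has strength at most~$r$ if and only if $F\cdot\varphi$ does for a Zariski-dense set of $n\times N$ matrices~$\varphi$.
The same holds for slice rank and for border strength.
\end{corollary}

For cubics of slice rank at most~$r$, the example of~\cite{BDV}, this gives $N=O(r^4)$.
Our constants are large, and we do not improve on the value~$14$ from~\cite{FGOV} for $r=2$.

The argument for closures also controls the equations and the limits.

\begin{corollary}[Effective equations and limits]\label{cor:limits}
In the setting of Theorem~\ref{thm:main}, suppose that $\alpha:P_t\to Q_t$ and a set of equations for~$Z_t$ have degree at most~$e$, where $e\geq2$.
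Put $s=2+\dim P_t+\dim Q_t$.
There is an integer~$\sigma$ with $\log\sigma\leq s^{O_{d,t}(1)}\log e$ such that the following hold for all~$n$.
\begin{enumerate}
\item The closure of~$\alpha(Z_n)$ is the zero set of polynomials of degree at most~$\sigma$.
\item If~$k$ has characteristic zero, then every~$F$ in this closure can be written as
\[
F=\lim_{\eps\to0}\alpha(q(\eps)),
\]
where $q(\eps)$ is a $k((\eps))$-point of~$Z_n$ with a pole of order at most~$\sigma$.
If also $Z=P$, then~$F$ is a linear combination of at most~$e^2\sigma$ points of~$\alpha(P_n)$.
\end{enumerate}
\end{corollary}

For example, fix a closed subset~$Z$ of~$\Sym^D$.
By Draisma's theorem it is determined in some dimension~$t$, and so is~$Z^r$ for every~$r$.
Applying the corollary to the addition map on~$Z^r$ shows that the pole orders~$\sigma_{Z,r}$ of~\cite{BDESlimits} are at most $\exp(r^{O_Z(1)})$ for $r\geq2$.

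Lastly, a general restriction can be replaced by a random one.

\begin{corollary}[Deciding strength]\label{cor:algorithm}
Fix $D\geq2$.
There is a randomized algorithm that, given $r\geq2$ and a form~$F$ of degree~$D$ with rational coefficients, decides with probability at least~$2/3$ whether~$F$ has strength at most~$r$ over~$\mathbb C$.
Its running time is $\exp(r^{O_D(1)})$ times a polynomial in the input length.
The same holds for slice rank and for border strength.
\end{corollary}

\subsection{Noetherianity and local decoding}

Draisma's proof fixes a subspace on which some equation of the variety is visible and differentiates that equation.
Where the derivative does not vanish, part of the top-degree component of a tensor can be recovered from data of lower degree.
The locus where it does vanish is treated by Noetherian induction.
Neither the dimensions of the successive subspaces nor the number of loci is controlled along the way.

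The recovery of a polynomial from lower-degree data also occurs in theoretical computer science.
The Goldreich--Levin algorithm guesses the values of a linear function at a few points, and then determines its value at~$x$ by inspecting the corresponding translates of~$x$~\cite{GL}.
Bogdanov and Viola showed in a similar way that a biased polynomial is approximately a function of a few of its derivatives~\cite{BV}.
The number of translates in these arguments comes from a sampling estimate, which applies equally to all inputs.

We combine Draisma's induction on the degree with this form of decoding, using a dimension count as the sampling estimate.
The decoded values are then assembled by the self-correction argument for Reed--Muller codes~\cite{AKKLR}, which in our setting resembles Weil's construction of a group from generic data~\cite{Weil}.
The role of probability is played by the generic point of a valuation ring, a standard object in the model theory of valued fields~\cite{HHM}.
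We prove the facts we need about it, starting from quantifier elimination.

\subsection{Outline of the proof}

The equation $\alpha(q)=F$ amounts to a family of constraints $\alpha(q\cdot A)=F\cdot A$, one for each $n\times t$ matrix~$A$.
Each of them concerns only the \emph{local view} $q\cdot A$, which lies in the space $G=P_t$ of dimension $g=r-1$.
We assume that the constraints can be satisfied on a general subspace of dimension~$N$, and wish to satisfy all of them.
The difficulty is that solutions on different subspaces need not be related.

If the unknown has degree zero, then it is just a point of~$G$.
Such a point has~$g$ degrees of freedom, so it cannot be in special position with respect to each of $g+1$ general constraints.
Hence a point that satisfies these constraints satisfies them all.

Now let~$q$ be a solution of positive degree on a subspace.
Let $S\subseteq G$ be the set of vectors that can be added to all local views of~$q$ without violating a constraint.
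By the same dimension count, $S$ can be computed from the views at $g+1$ general matrices.
Choose matrices of the form $B+B_1,\dots,B+B_{g+1}$, and suppose that we know only the differences
\[
w_j(B)=q\cdot(B+B_j)-q\cdot B.
\]
Running the computation on these differences returns the translate $S+q\cdot B$.
This determines the view $q\cdot B$ modulo the group~$H$ of translations that preserve~$S$, and changing a view by an element of~$H$ does no harm.

The maps~$w_j$ have degree at most $d-1$, and together they have about~$g^2$ coordinates.
We take them as the unknowns of a \emph{derived system}, which asks that the decoded views be locally consistent with some solution.
By induction, the derived system has a solution on the whole space.
Self-correction shows that the views decoded from it come from a single tensor, and this yields a solution of the original system.
Squaring the number of unknowns~$d$ times accounts for the exponent~$2^d$.

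For closures, we replace the equation $\alpha(q)=F$ by the congruence $\alpha(q)\equiv F \pmod{\eps}$, where~$q$ is allowed to have poles in~$\eps$.
The dimension count is insensitive to the order of these poles, so the bound stays the same.
Since the derived systems involve quantifiers, we carry out the induction for arbitrary definable constraints.

\section{Preliminaries}

We write $[n]=\{1,\dots,n\}$.
For a map~$\psi$ between abelian groups, let $\Delta_h\psi(x)=\psi(x+h)-\psi(x)$.
We say that~$\psi$ has \emph{additive degree at most~$d$} if $\Delta_{h_1}\cdots\Delta_{h_{d+1}}\psi=0$ for all $h_1,\dots,h_{d+1}$.
Polynomial maps of degree at most~$d$ have this property.
For $\omega\in\{0,1\}^s$ and a tuple $h=(h_1,\dots,h_s)$, we write $|\omega|=\sum_i\omega_i$ and $\omega\cdot h=\sum_i\omega_ih_i$.

\subsection{Polynomial functors}\label{sec:functors}

We use the contravariant convention, which differs from that of~\cite{Draisma} by a transposition.

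\begin{definition}[Polynomial functors]
A \emph{polynomial functor of degree at most~$d$} over an infinite field~$K$ is a sequence of finite-dimensional vector spaces~$P_n$, together with linear maps $P_n\to P_s$, $q\mapsto q\cdot A$, for $A\in K^{n\times s}$.
We require that identity matrices act as the identity, that $(q\cdot A)\cdot B=q\cdot(AB)$, and that $A\mapsto q\cdot A$ be polynomial of degree at most~$d$.

A \emph{polynomial transformation} $\alpha:P\to Q$ is a sequence of polynomial maps $\alpha:P_n\to Q_n$ with $\alpha(q\cdot A)=\alpha(q)\cdot A$.
A \emph{closed subset} of~$P$ is a sequence of Zariski-closed sets $Z_n\subseteq P_n$ with $Z_n\cdot A\subseteq Z_s$ for all $A\in K^{n\times s}$.
\end{definition}

These objects extend to larger fields, and we keep the same notation for the extensions.

\begin{lemma}[Coordinate decomposition]\label{lem:decomp}
Given~$n$ and~$d$, there are integers~$\mu_I$, indexed by the sets $I\subseteq[n]$ of size at most~$d$, such that
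\[
\psi(x_1+\dots+x_n)=\sum_{|I|\leq d}\mu_I\,\psi\Big(\sum_{i\in I}x_i\Big)
\]
for every map~$\psi$ of additive degree at most~$d$ and all $x_1,\dots,x_n$.
\end{lemma}

\begin{proof}
The left-hand side equals $\prod_i(1+\Delta_{x_i})\psi(0)$.
Expand the product, discard the terms with more than~$d$ differences, and expand the remaining differences.
\end{proof}

Let~$\pi_I$ be the $n\times n$ matrix of the projection onto the coordinates in~$I$.
If $|I|\leq s$, then $\pi_I=U_IV_I$ for zero-one matrices~$U_I$ and~$V_I$ of sizes $n\times s$ and $s\times n$.
For a functor~$P$ of degree at most $d\leq s$, the lemma gives
\begin{equation}\label{eq:decomp}
q=\sum_{|I|\leq d}\mu_I\,(q\cdot U_I)\cdot V_I\qquad\text{for all $q\in P_n$.}
\end{equation}
In particular, $\dim P_n\leq(n+1)^d\dim P_s$.

\subsection{Valued fields and definable sets}

Let~$K$ be a field with a valuation~$v$, possibly trivial, where $v(0)=\infty$.
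We denote the valuation ring by~$\Oc$, the residue field by~$\kappa$, and the residue of $x\in\Oc$ by~$\bar x$.
The valuation of a vector or of a polynomial is the least valuation of its coefficients.
A subset of~$K^a$ is \emph{definable} if it can be described by a first-order formula built from polynomials with coefficients in~$K$, equalities and comparisons of valuations.

\begin{definition}[Admissible fields]
We call~$K$ \emph{admissible} if~$\kappa$ is algebraically closed and, for every definable set $X\subseteq K^a$, there are polynomials $f_1,\dots,f_\ell$ over~$K$ such that membership of~$x$ in~$X$ depends only on the tuple
\[
\vv(x)=\big(v(f_1(x)),\dots,v(f_\ell(x))\big).
\]
We then say that the~$f_i$ \emph{present}~$X$.
Such tuples are compared coordinatewise.
\end{definition}

\begin{lemma}\label{lem:admissible}
Let~$k$ be algebraically closed.
The following fields are admissible, with residue field~$k$: the field~$k$ with the trivial valuation; the algebraic closure of~$k((\eps))$; and, if~$k$ has characteristic zero, the field~$k((\eps))$.
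\end{lemma}

\begin{proof}
In the first case, definable sets are constructible by Chevalley's theorem.
In the second, they are Boolean combinations of sets of the form $\{v(f)\leq v(f')\}$, by Robinson's quantifier elimination for algebraically closed valued fields~\cite{Robinson} (see also~\cite{HHM}).

For the third case, let $\ac(z)$ be the leading coefficient of a Laurent series~$z$.
For each $\lambda\in k^\times$, the map $\ac_\lambda(z)=\lambda^{v(z)}\ac(z)$, with $\ac_\lambda(0)=0$, is an angular component map.
Pas's theorem eliminates quantifiers over the valued field in the theory of henselian fields of residue characteristic zero with an angular component map~\cite[Theorem~4.1]{Pas}.
Apply it to a given formula, treating the parameters as additional variables, and then apply Chevalley's theorem in~$k$.
We obtain integer polynomials $f=(f_1,\dots,f_\ell)$ and $h_1,\dots,h_m$ such that the truth of the formula at~$x$ is determined by the valuations $v(f_i(x))$ and by the set of~$j$ with $h_j(\ac_\lambda f(x))=0$.
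The rule that determines it is the same for all~$\lambda$.

Fix~$x$, and give the $i$-th variable of~$h_j$ the weight $v(f_i(x))$.
Let~$h_{j,u}$ be the sum of the terms of~$h_j$ of finite weight~$u$.
Then
\[
h_j(\ac_\lambda f(x))=\sum_u\lambda^u\,h_{j,u}(\ac f(x)).
\]
For all but finitely many~$\lambda$, this vanishes exactly when all of its coefficients do, that is, when $v(h_{j,u}(f(x)))>u$ for all~$u$.
Hence the set is presented by the~$f_i$ together with the finitely many polynomials $h'(f)$, where~$h'$ is a sum of some of the terms of some~$h_j$.
\end{proof}

\subsection{General points}

From here to the end of Section~\ref{sec:main}, the field~$K$ is admissible.

\begin{definition}[Almost all]
A property holds for \emph{almost all} $x\in\Oc^a$ if there is a nonzero polynomial~$h$ over~$\kappa$ such that it holds whenever $h(\bar x)\neq0$.
\end{definition}

Sets of the form $\{h(\bar x)\neq0\}$ are nonempty, definable and closed under finite intersections.
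For any polynomial~$f$ over~$K$, we have
\begin{equation}\label{eq:gauss}
v(f(x))\geq v(f)\quad\text{for all $x\in\Oc^a$, with equality for almost all~$x$.}
\end{equation}
To see this for $f\neq0$, divide~$f$ by a coefficient of least valuation and reduce.

\begin{lemma}\label{lem:rules}
The following rules hold.
\begin{itemize}
\item \emph{Zero-one law.} A definable subset of~$\Oc^a$, or else its complement, contains almost all points.
\item \emph{Fubini.} If $X\subseteq\Oc^a\times K^b$ is definable, then so is
\[
X^*=\{y\in K^b:\ (x,y)\in X\text{ for almost all }x\}.
\]
Moreover, $X$ contains almost all points of~$\Oc^{a+b}$ if and only if~$X^*$ contains almost all points of~$\Oc^b$.
\item \emph{Change of variables.} Let $\pi:\Oc^a\to\Oc^b$ be a surjective polynomial map with coefficients in~$\Oc$.
A property that holds at almost all points of~$\Oc^b$ holds at~$\pi(x)$ for almost all~$x$.
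For definable properties, the converse is also true.
\end{itemize}
\end{lemma}

\begin{proof}
The first rule follows by applying~\eqref{eq:gauss} to a presentation.
For the second, let the~$f_i$ present~$X$ and put $\vv_y=(v(f_i(\cdot,y)))_i$.
By~\eqref{eq:gauss}, we have $y\in X^*$ if and only if there is an $x\in\Oc^a$ with $\vv(x,y)=\vv_y$ and $(x,y)\in X$.
This condition is definable.
Furthermore, the tuple $(v(f_i))_i$ equals~$\vv_y$ for almost all~$y$, and equals $\vv(x,y)$ for almost all~$(x,y)$.
So both sides of the stated equivalence say that this tuple is one of those that imply membership in~$X$.

For the third rule, the reduction~$\bar\pi$ is surjective, so $h\circ\bar\pi\neq0$ whenever $h\neq0$.
The converse follows by applying this to the complement and using the zero-one law.
\end{proof}

The next lemma is our sampling estimate.
The sample size does not depend on the degree of~$f$, and the same sample works for every~$y$, integral or not.

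\begin{lemma}[Sampling]\label{lem:sampling}
Let $f(x,y)$ be a polynomial over~$K$ in the variables $x\in K^a$ and $y\in K^g$.
For almost all $(x_1,\dots,x_{g+1})\in(\Oc^a)^{g+1}$, we have
\[
\min_j v(f(x_j,y))=v(f(\cdot,y))\qquad\text{for every $y\in K^g$.}
\]
\end{lemma}

\begin{proof}
Let $p_1(y),\dots,p_L(y)$ be the coefficients of~$f$ as a polynomial in~$x$.
There is nothing to prove for those~$y$ at which they all vanish.
For any other~$y$, divide $f(\cdot,y)$ by a coefficient of least valuation and reduce.
This gives a nonzero polynomial~$h_y$ over~$\kappa$, defined up to a scalar, and $v(f(x,y))>v(f(\cdot,y))$ if and only if $h_y(\bar x)=0$.
Let $W\subseteq\mathbb P^{L-1}(\kappa)$ be the Zariski closure of the set of all~$h_y$.

We claim that $\dim W\leq g$.
Consider the forms~$\Phi$ of degree~$u$ over~$K$ for which $\Phi(p_1,\dots,p_L)$ is the zero polynomial.
They make up a subspace of codimension~$O(u^g)$ as $u\to\infty$, since $\Phi(p_1,\dots,p_L)$ always has degree~$O(u)$ in~$g$ variables.
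This subspace has a basis with coefficients in~$\Oc$ and with linearly independent reductions: take any basis, and normalize a maximal square submatrix whose determinant has least valuation to be the identity.
These reductions vanish on~$W$.
The Hilbert function of~$W$ is therefore~$O(u^g)$, which proves the claim.

It follows that the variety
\[
\{(h,\xi_1,\dots,\xi_{g+1})\in W\times(\kappa^a)^{g+1}:\ h(\xi_j)=0\text{ for all }j\}
\]
has dimension at most $g+(g+1)(a-1)<(g+1)a$.
Its projection to $(\kappa^a)^{g+1}$ lies in a hypersurface, and every tuple whose residue avoids this hypersurface has the required property.
\end{proof}

\section{The main argument}\label{sec:main}

This section proves a local-to-global principle for definable constraints on an unknown tensor.
The upper bounds stated in the Introduction will be deduced from it in Section~\ref{sec:proofs}.

\begin{definition}[Local systems]
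Let~$P$ be a polynomial functor over~$K$ and let $t\geq1$.
A \emph{$t$-local system} for~$P$ in~$n$ variables is a definable set $X\subseteq\Oc^{n\times t}\times P_t$.
A \emph{solution} is an element $q\in P_n$ such that
\[
(A,\,q\cdot A)\in X\qquad\text{for almost all $A\in\Oc^{n\times t}$.}
\]
Given $\varphi\in\Oc^{n\times N}$, a \emph{solution along~$\varphi$} is an element $q\in P_N$ such that
\[
(\varphi B,\,q\cdot B)\in X\qquad\text{for almost all $B\in\Oc^{N\times t}$.}
\]
\end{definition}

By Lemma~\ref{lem:rules}, the set of~$\varphi$ along which~$X$ has a solution is definable.

\begin{theorem}[Local-to-global principle]\label{thm:local}
For all $d,g\geq0$ and $t\geq1$ there is an integer $N_d(t,g)=O_{d,t}\big((g+1)^{2^d}\big)$ with the following property.
Let~$P$ be a polynomial functor of degree at most~$d$ over an admissible field, with $\dim P_t=g$, and let $n\geq N\geq N_d(t,g)$.
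If a $t$-local system for~$P$ in~$n$ variables has a solution along almost every $\varphi\in\Oc^{n\times N}$, then it has a solution.
\end{theorem}

Throughout the proof we write
\[
G=P_t,\qquad m=g+1,\qquad T=t(d+2).
\]
Section~\ref{sec:gluing} shows that locally consistent views, known only modulo a subgroup of~$G$, come from a single tensor.
Section~\ref{sec:derived} constructs the derived system and relates its solutions to those of the original one.
The induction is carried out in Section~\ref{sec:induction}.

\subsection{From local views to a tensor}\label{sec:gluing}

Let~$H$ be a definable additive subgroup of~$G$, not necessarily a subspace.
A map $\psi:\Oc^a\to G/H$ is \emph{definable} if the set $\{(x,y): y\in\psi(x)\}$ is.
We will use the following observation, which needs no definability:
\begin{equation}\label{eq:vanish}
\parbox{0.8\textwidth}{a map on~$\Oc^a$ of additive degree at most~$d$ that vanishes at almost all points vanishes everywhere.}
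\end{equation}
Indeed, given~$x$, for almost all $h\in(\Oc^a)^{d+1}$ the map vanishes at every point $x+\omega\cdot h$ with $\omega\neq0$, and hence also at~$x$.

The proof of the next lemma follows the argument of~\cite{AKKLR}.

\begin{lemma}[Self-correction]\label{lem:correct}
Let $\psi:\Oc^a\to G/H$ be definable, and suppose that $\Delta_{h_1}\cdots\Delta_{h_{d+1}}\psi(x)=0$ for almost all $(x,h_1,\dots,h_{d+1})$.
Then there is a map $\tilde\psi:\Oc^a\to G/H$ of additive degree at most~$d$ that agrees with~$\psi$ at almost all points.
\end{lemma}

\begin{proof}
For $h\in(\Oc^a)^{d+1}$, put
\[
\delta(x;h)=\sum_{\omega\in\{0,1\}^{d+1}}(-1)^{|\omega|}\psi(x+\omega\cdot h).
\]
By assumption, $\delta(x;h)=0$ for almost all~$(x,h)$.
We have the identity
\[
\delta(x;h_1,h_2,\dots)-\delta(x;h_1',h_2,\dots)=\delta(x+h_1';\,h_1-h_1',h_2,\dots),
\]
and similar identities for the other coordinates.
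Fix any~$x$.
By a change of variables, the right-hand side vanishes for almost all $(h_1',h_1,h_2,\dots)$.
Changing the coordinates one at a time, we get $\delta(x;h)=\delta(x;h')$ for almost all~$(h,h')$.
By Fubini, there is then a value~$\delta(x)$ that $\delta(x;h)$ takes for almost all~$h$.
Fubini also shows that $\delta(x)=0$ for almost all~$x$.

Define $\tilde\psi(x)=\psi(x)-\delta(x)$.
For every~$x$,
\begin{equation}\label{eq:correct}
\tilde\psi(x)=-\sum_{\omega\neq0}(-1)^{|\omega|}\psi(x+\omega\cdot h)\qquad\text{for almost all~$h$.}
\end{equation}
Fix~$x$ and $z=(z_1,\dots,z_{d+1})$, and consider tuples $h^{0},\dots,h^{d+1}\in(\Oc^a)^{d+1}$.
For almost all of them, equation~\eqref{eq:correct} holds at each point $x+\eta\cdot z$, $\eta\in\{0,1\}^{d+1}$, with $h=h^0+\sum_j\eta_jh^j$.
Summing with signs gives
\begin{multline*}
\sum_\eta(-1)^{|\eta|}\tilde\psi(x+\eta\cdot z)\\
=-\sum_{\omega\neq0}(-1)^{|\omega|}\,\delta\big(x+\omega\cdot h^0;\ z_1+\omega\cdot h^1,\dots,z_{d+1}+\omega\cdot h^{d+1}\big).
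\end{multline*}
Each term on the right vanishes for almost all $(h^0,\dots,h^{d+1})$, because $\omega\neq0$.
Hence the left-hand side is zero.
\end{proof}

\begin{lemma}[Gluing]\label{lem:glue}
Let $\psi:\Oc^{n\times t}\to G/H$ be definable.
Suppose that for almost all $E\in\Oc^{n\times T}$ there is an $R\in P_T$ such that
\[
\psi(EC)=R\cdot C+H\qquad\text{for almost all $C\in\Oc^{T\times t}$.}
\]
Then there is a $q\in P_n$ such that $\psi(A)=q\cdot A+H$ for almost all $A\in\Oc^{n\times t}$.
\end{lemma}

\begin{proof}
The map $C\mapsto R\cdot C$ has degree at most~$d$.
So, for almost all~$E$ and then almost all $(C_0,\dots,C_{d+1})$, we have
\[
\Delta_{EC_1}\cdots\Delta_{EC_{d+1}}\psi(EC_0)=0.
\]
Since $T=t(d+2)$, the map $(E,C_0,\dots,C_{d+1})\mapsto(EC_0,\dots,EC_{d+1})$ is surjective.
By Fubini and a change of variables, $\psi$ satisfies the hypothesis of Lemma~\ref{lem:correct}.
Let~$\tilde\psi$ be the map that it provides.

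For almost all~$E$, there is an~$R$ such that $\tilde\psi(EC)=R\cdot C+H$ for almost all~$C$, and hence for all~$C$ by~\eqref{eq:vanish}.
Let~$\mathcal M$ be the group of all maps $\Oc^{T\times t}\to G/H$, and let~$\mathcal M_0$ be the subgroup of those of the form $C\mapsto R\cdot C+H$.
The map
\[
\Oc^{n\times T}\to\mathcal M/\mathcal M_0,\qquad E\mapsto\big(C\mapsto\tilde\psi(EC)\big)+\mathcal M_0,
\]
has additive degree at most~$d$ and vanishes at almost all points.
By~\eqref{eq:vanish}, it vanishes at every~$E$.

For $|I|\leq d$, factor $\pi_I=U_IV_I$ as in Section~\ref{sec:functors}, with $s=T$.
Taking $E=U_I$ gives an $R_I\in P_T$ such that $\tilde\psi(U_IC)=R_I\cdot C+H$ for all~$C$.
Applying Lemma~\ref{lem:decomp} to $A=\sum_i\pi_{\{i\}}A$, we find
\[
\tilde\psi(A)=\sum_{|I|\leq d}\mu_I\,\tilde\psi(U_IV_IA)=\Big(\sum_{|I|\leq d}\mu_I\,R_I\cdot V_I\Big)\cdot A+H.
\]
The element in parentheses is the desired~$q$.
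\end{proof}

\subsection{Lowering the degree}\label{sec:derived}

Suppose that $d\geq1$.
Fix a $t$-local system~$X$ and polynomials $f_i(A,y)$ that present it, and write $\vv(A,y)$ for their tuple of valuations.

\subsubsection{The derived system}

Let~$P'_n$ be the space of pairs~$(w,c)$, where $w:K^{n\times t}\to G^m$ is a polynomial map of degree at most $d-1$ and $c\in G^m$.
With the restrictions
\[
(w,c)\cdot E=\big(C\mapsto w(EC),\ c\big),
\]
these spaces form a polynomial functor~$P'$ of degree at most $d-1$, and
\begin{equation}\label{eq:size}
g':=\dim P'_T=g(g+1)\bigg(1+\binom{tT+d-1}{d-1}\bigg).
\end{equation}

Given $\Lambda=(\Lambda_1,\dots,\Lambda_m)\in(\Oc^{n\times t})^m$ and $c\in G^m$, put $\tau=\vv(\Lambda_1,c_1)$.
For $A\in\Oc^{n\times t}$ and $z\in G^m$, define the \emph{decoded set}
\[
M(A,z)=\big\{y\in G:\ \vv(\Lambda_j+A,\ y+z_j)\geq\tau\text{ for all }j\in[m]\big\}.
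\]
Finally, put
\[
S=M(0,c)\qquad\text{and}\qquad H=\{u\in G:\ S+u=S\}.
\]
The objects $\tau$, $M$, $S$ and~$H$ depend on~$\Lambda$ and~$c$, which we omit from the notation.

\begin{definition}[Derived system]
The set $X^\Lambda\subseteq\Oc^{n\times T}\times P'_T$ consists of the pairs $(E,(w,c))$ for which $(\Lambda_1,c_1)\in X$ and there is an $R\in P_T$ such that, for almost all $C\in\Oc^{T\times t}$:
\begin{itemize}
\item[(a)] $M(EC,\,w(C))=S+R\cdot C$;
\item[(b)] $\vv(EC,\,R\cdot C+u)\geq\tau$ for all $u\in H$;
\item[(c)] $\vv(EC,\,R\cdot C)=\tau$.
\end{itemize}
\end{definition}

By Lemma~\ref{lem:rules}, these conditions are definable jointly in~$\Lambda$ and $(E,(w,c))$.
In particular, each~$X^\Lambda$ is a $T$-local system for~$P'$.

\subsubsection{Passing to the derived system}

Suppose that $N=mt+N'$ with $N'\geq t$.
We split a matrix in $\Oc^{n\times N}$ as $(\Lambda,\varphi')$, where~$\Lambda$ consists of the first~$m$ blocks of~$t$ columns and $\varphi'\in\Oc^{n\times N'}$.

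\begin{lemma}[Completeness]\label{lem:complete}
Suppose that~$X$ has a solution along $\varphi\in\Oc^{n\times N}$.
Then, for almost all $\gamma\in\Oc^{N\times N}$, writing $\varphi\gamma=(\Lambda,\varphi')$, the system~$X^\Lambda$ has a solution along~$\varphi'$.
\end{lemma}

\begin{proof}
Let $q\in P_N$ be a solution along~$\varphi$.
Let~$\tau_0$ be the tuple of valuations of the polynomials $B\mapsto f_i(\varphi B,q\cdot B)$, and put
\[
S_0=\big\{y\in G:\ \vv(\varphi B,\ y+q\cdot B)\geq\tau_0\text{ for all }B\in\Oc^{N\times t}\big\}.
\]
Call~$B$ \emph{typical} if $\vv(\varphi B,q\cdot B)=\tau_0$ and $(\varphi B,q\cdot B)\in X$.
By~\eqref{eq:gauss}, we have $0\in S_0$ and almost all~$B$ are typical.
Call a tuple $(B_1,\dots,B_m)$ \emph{faithful} if
\[
S_0=\big\{y\in G:\ \vv(\varphi B_j,\ y+q\cdot B_j)\geq\tau_0\text{ for all }j\in[m]\big\}.
\]
Lemma~\ref{lem:sampling}, applied to each polynomial $(B,y)\mapsto f_i(\varphi B,y+q\cdot B)$, shows that almost all tuples are faithful.

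Write $\gamma=(B_1,\dots,B_m,B')$, so that $\Lambda_j=\varphi B_j$ and $\varphi'=\varphi B'$.
Define $(w,c)\in P'_{N'}$ by
\[
c_j=q\cdot B_j,\qquad w_j(L)=q\cdot(B_j+B'L)-q\cdot(B'L)\quad\text{for $L\in K^{N'\times t}$.}
\]
Each~$w_j$ has degree at most $d-1$, since the terms of degree~$d$ cancel.

Let $D\in\Oc^{N'\times T}$ and $C\in\Oc^{T\times t}$, and put $B=B'DC$.
By a change of variables, for almost all $(\gamma,D,C)$ the matrices~$B_1$ and~$B$ are typical and the tuples $(B_j)_j$ and $(B_j+B)_j$ are faithful.
Suppose that this is the case.
Then $\tau=\tau_0$, $(\Lambda_1,c_1)\in X$ and $S=S_0$.
Put $E=\varphi'D$ and $R=q\cdot(B'D)$, so that $EC=\varphi B$ and $R\cdot C=q\cdot B$.
A vector~$y$ lies in $M(EC,w(DC))$ if and only if
\[
\vv\big(\varphi(B_j+B),\ (y-q\cdot B)+q\cdot(B_j+B)\big)\geq\tau_0\qquad\text{for all~$j$,}
\]
and by faithfulness this means that $y-q\cdot B\in S$.
This is condition~(a) for the pair $(E,(w,c)\cdot D)$.
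Since $0\in S$, we have $H\subseteq S=S_0$, which gives~(b).
Condition~(c) holds because~$B$ is typical.

The element~$R$ does not depend on~$C$.
By Fubini, for almost all~$\gamma$ we therefore have $(\varphi'D,(w,c)\cdot D)\in X^\Lambda$ for almost all~$D$.
\end{proof}

\subsubsection{Returning to the original system}

\begin{lemma}[Soundness]\label{lem:sound}
Suppose that $n\geq T$.
If~$X^\Lambda$ has a solution for some~$\Lambda$, then~$X$ has a solution.
\end{lemma}

\begin{proof}
Let $(w,c)\in P'_n$ be a solution of~$X^\Lambda$.
This fixes $\tau$, $M$, $S$ and~$H$, and we have $(\Lambda_1,c_1)\in X$.
For almost all $E\in\Oc^{n\times T}$ there is an $R_E\in P_T$ such that (a)--(c) hold for almost all~$C$, with $w(EC)$ in place of~$w(C)$.

For $A\in\Oc^{n\times t}$, the set $\{y\in G: M(A,w(A))=S+y\}$ is either empty or a coset of~$H$.
Let~$\psi(A)$ be this coset if it exists, and put $\psi(A)=H$ otherwise.
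The map~$\psi$ is definable, and by~(a) it satisfies the hypothesis of Lemma~\ref{lem:glue}.
Hence the set
\[
\mathcal Q=\{q\in P_n:\ \psi(A)=q\cdot A+H\text{ for almost all }A\}
\]
is nonempty.

Let $q\in\mathcal Q$.
For almost all~$E$ we have
\begin{equation}\label{eq:agree}
(R_E-q\cdot E)\cdot C\in H
\end{equation}
for almost all~$C$.
Condition~(b) then gives $\vv(EC,q\cdot EC)\geq\tau$ for almost all~$C$.
By Fubini and a change of variables,
\begin{equation}\label{eq:lower}
\vv(A,\,q\cdot A)\geq\tau\qquad\text{for almost all~$A$.}
\end{equation}
This holds for every $q\in\mathcal Q$, and it remains to find one for which it is an equality.

Fix $q\in\mathcal Q$.
Since $n\geq T$, almost all~$E$ have a $T\times T$ minor that is a unit.
Choose such an~$E$ for which~$R_E$ exists and~\eqref{eq:agree} holds for almost all~$C$.
By~\eqref{eq:vanish}, it then holds for all $C\in\Oc^{T\times t}$.
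Let $E^+\in\Oc^{T\times n}$ be a left inverse of~$E$, and put
\[
\hat q=q+(R_E-q\cdot E)\cdot E^+.
\]
Taking $C=E^+A$ in~\eqref{eq:agree} shows that $\hat q\in\mathcal Q$.
Moreover $\hat q\cdot E=R_E$, so by~(c) there is a matrix $A_0=EC$ with $\vv(A_0,\hat q\cdot A_0)=\tau$.

Now apply~\eqref{eq:gauss} to the polynomials $A\mapsto f_i(A,\hat q\cdot A)$.
Their tuple of valuations is at least~$\tau$ by~\eqref{eq:lower}, and at most~$\tau$ by evaluation at~$A_0$.
Thus $\vv(A,\hat q\cdot A)=\tau=\vv(\Lambda_1,c_1)$ for almost all~$A$.
Since the~$f_i$ present~$X$ and $(\Lambda_1,c_1)\in X$, the element~$\hat q$ is a solution.
\end{proof}

\subsection{Completing the induction}\label{sec:induction}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
With~$g'$ as in~\eqref{eq:size}, define
\[
N_0(t,g)=t(g+1),\qquad N_d(t,g)=t(g+1)+N_{d-1}(T,g').
\]
Since $g'+1=O_{d,t}((g+1)^2)$, we have $N_d(t,g)=O_{d,t}((g+1)^{2^d})$.
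Note also that $N_d(t,g)\geq t$.
Let~$X$ be a system as in the theorem, presented by polynomials~$f_i$.
We argue by induction on~$d$.

Suppose that $d=0$.
Choose~$\varphi$ such that~$X$ has a solution~$q$ along~$\varphi$, and such that the first~$m$ blocks $\varphi_1,\dots,\varphi_m$ of~$t$ columns of~$\varphi$ satisfy the conclusion of Lemma~\ref{lem:sampling} for every~$f_i$.
The vector $y=q\cdot B\in G$ does not depend on~$B$.
Let $f_i^\varphi$ be the polynomial $B\mapsto f_i(\varphi B,y)$.
Then
\[
v(f_i(\cdot,y))\leq v(f_i^\varphi)\leq\min_jv(f_i(\varphi_j,y))=v(f_i(\cdot,y)).
\]
So the value of $\vv(A,y)$ at almost all~$A$ equals the value of $\vv(\varphi B,y)$ at almost all~$B$.
Hence $(A,y)\in X$ for almost all~$A$.
The restriction of~$q$ along any $N\times n$ matrix has all of its local views equal to~$y$, and is therefore a solution.

Now let $d\geq1$, and put $N'=N-mt\geq N_{d-1}(T,g')\geq T$.
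The set
\[
\mathcal G=\{(\Lambda,\varphi')\in\Oc^{n\times N}:\ X^\Lambda\text{ has a solution along }\varphi'\}
\]
is definable.
By Lemma~\ref{lem:complete} and Fubini, we have $\varphi\gamma\in\mathcal G$ for almost all~$(\varphi,\gamma)$.
By a change of variables, $\mathcal G$ contains almost all points.
Using Fubini once more, we find a~$\Lambda$ such that~$X^\Lambda$ has a solution along almost every~$\varphi'$.
By induction $X^\Lambda$ has a solution, and by Lemma~\ref{lem:sound} so does~$X$.
\end{proof}

\section{Proving the main results}\label{sec:proofs}

To apply Theorem~\ref{thm:local} to closures, we need to approximate their points along curves in a fixed dimension.
The following estimate is standard; the argument goes back to Lehmkuhl and Lickteig~\cite{LL}.
We normalize the valuation so that $v(\eps)=1$.

\begin{lemma}\label{lem:curve}
Let~$k$ be algebraically closed and let $e\geq2$.
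Let $Z\subseteq k^a$ be the zero set of polynomials of degree at most~$e$, let $\alpha:k^a\to k^b$ be a polynomial map of degree at most~$e$, and let $\sigma\geq e^{(a+1)(b+1)}$.
Then the closure of~$\alpha(Z)$ is the zero set of polynomials of degree at most~$\sigma$.
For each~$F$ in this closure, there is a $k((\eps))$-point~$q$ of~$Z$ with
\[
v(q)\geq-\sigma\qquad\text{and}\qquad v(\alpha(q)-F)\geq1.
\]
\end{lemma}

\begin{proof}
By the degree of a variety we mean the sum of the degrees of its irreducible components.
The variety $\Gamma=\{(q,\,\alpha(q),\,q\otimes\alpha(q)):q\in Z\}\subseteq k^{a+b+ab}$ is defined by equations of degree at most~$e$, so B\'ezout's inequality gives $\deg\Gamma\leq\sigma$.
The closure of a linear projection of~$\Gamma$ has no larger degree, and a variety of degree at most~$\sigma$ is the zero set of polynomials of degree at most~$\sigma$; see~\cite{Heintz} for these three facts.
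This proves the first claim.

The projective closure of~$\Gamma$ lies in the Segre variety $\mathbb P^a\times\mathbb P^b$.
Its image in~$\mathbb P^b$ is closed, so it has a point~$z$ lying over~$F$.
If $z\in\Gamma$, then a constant~$q$ will do.
Otherwise, $z$ lies in the closure of a component of~$\Gamma$ of some dimension $u\geq1$.
Intersect this closure with $u-1$ general hyperplanes through~$z$.
The result is a curve through~$z$, of degree at most~$\sigma$, with only finitely many points at infinity.
Take a branch of it at~$z$, with local parameter~$\eps$.
Along this branch, the affine coordinates are Laurent series whose pole orders are bounded by the degree of the curve, and~$\alpha(q)$ tends to~$F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $N\geq N_d(t,r-1)$.
The implications $(1)\Rightarrow(2)\Rightarrow(3)$ are clear, so assume~$(3)$.
If $n\leq N$, then the dense set contains a matrix~$\varphi$ with a right inverse~$\varphi^+$, and $F=(F\cdot\varphi)\cdot\varphi^+\in Y_n$.
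We may thus assume that $n>N$.

In both cases below, $K$ is an admissible extension of~$k$ with residue field~$k$, and~$X$ is a system that has a solution along every~$\varphi$ in a Zariski-dense subset of~$k^{n\times N}$.
By the zero-one law, $X$ then has a solution along almost every $\varphi\in\Oc^{n\times N}$, so Theorem~\ref{thm:local} applies.

\emph{Images.}
Let $K=k$ with the trivial valuation, and let
\[
X=\{(A,y):\ y\in Z_t,\ \alpha(y)=F\cdot A\}.
\]
Any $q\in Z_N$ with $\alpha(q)=F\cdot\varphi$ is a solution along~$\varphi$.
Hence~$X$ has a solution $q\in P_n$.
The conditions $q\cdot A\in Z_t$ and $(\alpha(q)-F)\cdot A=0$ are closed, so they hold for all~$A$.
The first gives $q\in Z_n$.
The second gives $\alpha(q)=F$, by~\eqref{eq:decomp} applied to~$Q$.

\emph{Closures.}
Let~$K$ be the algebraic closure of~$k((\eps))$.
If~$k$ has characteristic zero, we take $K=k((\eps))$ instead.
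Valuations of tensors are computed in bases defined over~$k$.
Let~$e$ and~$s$ be as in Corollary~\ref{cor:limits}, and put
\begin{equation}\label{eq:sigma}
\sigma=e^{s^2(N+1)^{2t}}.
\end{equation}
In every dimension~$u$, the set~$Z_u$ is defined by the pullbacks of the equations of~$Z_t$ along the linear maps $q\mapsto q\cdot A$, and~\eqref{eq:decomp} shows that $\alpha:P_u\to Q_u$ has degree at most~$e$.
For $u\leq N$, both $1+\dim P_u$ and $1+\dim Q_u$ are at most $s(N+1)^t$.
So Lemma~\ref{lem:curve} applies with this~$\sigma$ in all dimensions $u\leq N$.
Let
\[
X=\{(A,y):\ y\in Z_t(K),\ \ v(y)\geq-\sigma,\ \ v(\alpha(y)-F\cdot A)\geq1\}.
\]
Restriction along a matrix with entries in~$\Oc$ does not decrease valuations.
Hence, if $F\cdot\varphi\in Y_N$, then the point given by Lemma~\ref{lem:curve} is a solution along~$\varphi$.
It follows that~$X$ has a solution $q\in P_n(K)$.

By~\eqref{eq:gauss}, the three conditions defining~$X$ hold at $(A,q\cdot A)$ for all $A\in\Oc^{n\times t}$.
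Using~\eqref{eq:decomp} for~$P$ and for~$Q$, we conclude that
\begin{equation}\label{eq:limit}
q\in Z_n(K),\qquad v(q)\geq-\sigma,\qquad v(\alpha(q)-F)\geq1.
\end{equation}
Let~$h$ be a polynomial over~$k$ that vanishes on~$\alpha(Z_n)$.
By the Nullstellensatz, $h\circ\alpha$ also vanishes on~$Z_n(K)$, so $h(\alpha(q))=0$.
Passing to the residue field gives $h(F)=0$.
Hence~$F$ lies in the closure of~$\alpha(Z_n)$.
\end{proof}

The statement about strength follows by treating each pattern of degrees separately.

\begin{proof}[Proof of Corollary~\ref{cor:strength}]
For $d_1,\dots,d_r\in[D-1]$, consider the transformation
\[
\bigoplus_{i=1}^r\big(\Sym^{d_i}\oplus\Sym^{D-d_i}\big)\to\Sym^D,\qquad(g_i,h_i)_i\mapsto\sum_ig_ih_i.
\]
Theorem~\ref{thm:main} applies to it with $d=D-1$, $t=D$ and $\dim P_t=O_D(r)$, so one $N=O_D(r^{2^{D-1}})$ works for all choices of the~$d_i$.
The forms of strength at most~$r$ make up the union of these images, and those of border strength at most~$r$ make up the union of their closures.
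If $F\cdot\varphi$ lies in such a finite union for a dense set of~$\varphi$, then the same is true for one of its members, because the space of matrices is irreducible.
Slice rank is the case $d_1=\dots=d_r=1$.
\end{proof}

The bounds on equations and limits can be read off from the proof of Theorem~\ref{thm:main}.

\begin{proof}[Proof of Corollary~\ref{cor:limits}]
Take $N=N_d(t,r-1)$ and~$\sigma$ as in~\eqref{eq:sigma}.
By Lemma~\ref{lem:curve}, the closure of~$\alpha(Z_N)$ is defined in degree at most~$\sigma$.
By Theorem~\ref{thm:main}, the pullbacks of its equations define the closure of~$\alpha(Z_n)$ for every~$n$.
This proves~$(1)$.

The curve in~$(2)$ is given by Lemma~\ref{lem:curve} if $n\leq N$, and by~\eqref{eq:limit} with $K=k((\eps))$ if $n>N$.
Suppose that $Z=P$.
Discarding the terms of~$q(\eps)$ of degree greater than $(e-1)\sigma$ does not change $\alpha(q(\eps))$ modulo~$\eps$.
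After this truncation, $\alpha(q(\eps))$ is a polynomial in~$\eps$ of degree less than~$e^2\sigma$ with constant term~$F$.
Interpolation expresses~$F$ as a linear combination of its values at~$e^2\sigma$ nonzero points.
\end{proof}

For the algorithm, we restrict at random and then eliminate quantifiers in the remaining variables.

\begin{proof}[Proof of Corollary~\ref{cor:algorithm}]
Let $N=r^{O_D(1)}$ be as in Corollary~\ref{cor:strength}, and let~$W$ be the set of real forms in~$N$ variables that have the property in question over~$\mathbb C$.
Zariski and Euclidean closures of complex constructible sets agree, and there are at most $(r+1)^D$ unordered patterns of degrees.
So~$W$ is defined over the reals by a formula of length~$r^{O_D(1)}$, with at most two blocks of quantifiers and polynomials of bounded degree.
For a fixed number of blocks, real quantifier elimination takes singly exponential time~\cite[Theorem~14.16]{BPR}.
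We can thus compute, in time $L=\exp(r^{O_D(1)})$, a description of~$W$ by sign conditions on at most~$L$ integer polynomials~$h_i$ of degree at most~$L$.

The algorithm picks an $n\times N$ matrix~$\varphi$ with independent uniform entries in $[3DL^2]$, and accepts if $F\cdot\varphi\in W$.
It always accepts if~$F$ has the property.
Otherwise, Corollary~\ref{cor:strength} shows that the set of real~$\varphi$ with $F\cdot\varphi\in W$ has empty interior.
Let~$h$ be the product of those polynomials $\varphi\mapsto h_i(F\cdot\varphi)$ that are not identically zero.
All the signs are locally constant where $h\neq0$, so the algorithm accepts only if $h(\varphi)=0$.
Since $\deg h\leq DL^2$, the Schwartz--Zippel lemma bounds the probability of this event by~$1/3$.
\end{proof}

It remains to prove the lower bound, which comes from ideal membership.
We pack many relations into one generator, as in McCullough's ideals of large projective dimension~\cite{McCullough}, and iterate the construction in the spirit of Mayr and Meyer~\cite{MM}.

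\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Write $d=2j$, and let~$\rho$ be a large perfect $2^j$-th power.
For $i\in[j]$, let $n_i=\rho^{(3/2)^{i-1}/2}$.
These are integers, and they satisfy
\[
n_i^2=\rho\,n_1\cdots n_{i-1}\qquad\text{and}\qquad n_j=\rho^\beta.
\]
Take variables $a_{i,u}$, $b_{i,u}$ and~$z_i$ for $i\in[j]$ and $u\in[n_i]$.
For a multi-index $I=(u_1,\dots,u_i)$ of length $i\geq0$, put $a_I=a_{1,u_1}\cdots a_{i,u_i}$ and $b_I=b_{1,u_1}\cdots b_{i,u_i}$.
Put also $h_i=z_1^2\cdots z_i^2$, and let~$\delta$ denote the Kronecker delta.

For each $i\in[j]$, there are~$n_i^2$ quadrics $a_{i,u}b_{i,u'}-\delta_{uu'}z_i^2$.
We can therefore list them as $\theta_{i,l,I}$, where $l\in[\rho]$ and~$I$ has length $i-1$.
Let~$J$ be the ideal generated by the~$j\rho$ forms
\[
g_{i,l}=\sum_Ia_I\,\theta_{i,l,I},
\]
where~$g_{i,l}$ has degree~$i+1$.

We claim that $a_Ib_{I'}\equiv\delta_{II'}h_i\pmod J$ for all~$I$ and~$I'$ of length~$i$.
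This is trivial for $i=0$.
If it holds for $i-1$, then $b_Ig_{i,l}\equiv h_{i-1}\theta_{i,l,I}$ for each~$I$ of length $i-1$, and so
\begin{equation}\label{eq:pairing}
h_{i-1}\,a_{i,u}b_{i,u'}\equiv\delta_{uu'}h_i\pmod J\qquad\text{for all $u,u'\in[n_i]$.}
\end{equation}
Combining~\eqref{eq:pairing} with the claim for $i-1$ gives the claim for~$i$.

Next, we have $h_j\notin J$.
Indeed, $J$ is contained in the ideal generated by all the quadrics~$\theta_{i,l,I}$.
The quotient by that ideal is a tensor product of~$j$ graded algebras, one for each~$i$.
In the $i$-th factor $z_i^2\neq0$, because each quadric contains a monomial $a_{i,u}b_{i,u'}$ that appears in no other.

Now substitute linear forms in fewer than~$n_j$ variables for our variables.
Some combination $\sum_u\lambda_ua_{j,u}$, with $\lambda_{u'}=1$ for some~$u'$, is sent to zero.
By~\eqref{eq:pairing},
\[
h_j\equiv h_{j-1}\,b_{j,u'}\sum_u\lambda_ua_{j,u}\pmod J.
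\]
So the restriction of~$h_j$ lies in the ideal generated by the restrictions of the~$g_{i,l}$.

Finally, let $P=\bigoplus_{i,l}(\Sym^{i+1}\oplus\Sym^{d-i-1})$, and define
\[
\alpha\big((x_{i,l},y_{i,l})_{i,l}\big)=\Big((x_{i,l})_{i,l},\ \sum_{i,l}x_{i,l}\,y_{i,l}\Big).
\]
We have shown that $((g_{i,l})_{i,l},h_j)$ is not in the image of~$\alpha$, while all of its restrictions to fewer than~$\rho^\beta$ variables are.
Since $r=1+\dim P_d=\Theta_d(\rho)$, the theorem follows.
\end{proof}

This example concerns an image, and we do not know whether closures also require an exponent that is exponential in~$d$.
It also leaves open the possibility that $N=O_D(r)$ suffices in Corollary~\ref{cor:strength}.

\end{document}
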